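\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{lemA}{Lemma A1}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fe}{\mathfrak e}
\newcommand{\one}{\mathbf 1}
\newcommand{\vac}{\mathrm{vac}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\sn}[1]{[\![#1]\!]}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{One Particle States without a Coherent Cloud, and Complete Scattering, in Nelson's Massless Model with Charged Mesons}
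\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A nucleon with two charge states is coupled to massless charged mesons, with an ultraviolet cut-off and no infrared regularization. We prove that its meson cloud is not coherent. For a moving nucleon of large mass, at small coupling, the ground states of the infrared cut-off hamiltonians converge to a unique pure state which belongs to no coherent representation. For a nucleon of infinite mass we solve the scattering problem at every non-zero coupling and at all energies. The outgoing meson field alone acts irreducibly on the Hilbert space, in a representation which is not coherent and which carries half-integer charge. No degree of freedom of the nucleon survives the scattering.
\end{abstract}

\section*{Introduction}

Nelson's model \cite{Ne} couples a non-relativistic nucleon linearly to a scalar meson field. If the mesons are massless, infinitely many of them accompany the nucleon. Following Bloch and Nordsieck \cite{BN}, Fr\"ohlich \cite{Fr} described this cloud by a coherent representation depending on the velocity of the nucleon. Pizzo \cite{Pi} constructed the corresponding one particle (improper) states and scattering states. His construction was carried over to non-relativistic QED \cite{CFP} and simplified \cite{BDG}, and the one particle states are now available at any coupling, for almost all small momenta \cite{HHS}. For confined systems, Derezi\'nski and G\'erard \cite{DG} developed a scattering theory of coherent sectors. For finite-level sources coupled to one field, ground states of the infrared singular model were studied in \cite{Sp,BBKM,BHKP}, and asymptotic completeness was proved at small coupling with an infrared regularization \cite{DGK,FS}.

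In this body of work the infinite part of the cloud, when there is one, is a classical field. One wants to know whether this is a general law or a feature of commuting charges. Perturbative QCD points to the second answer \cite{DFT}. Non-coherent representations of positive energy can be introduced by hand \cite{KPR}, but we know of no hamiltonian whose dynamics has been proved to force one.

This paper decides the question in the simplest non-abelian version of Nelson's model. The nucleon is a proton or a neutron, and it changes its charge whenever it emits a meson. At infinite mass this is the spin-boson model with two Ohmic baths. For that model, perturbative and numerical renormalization \cite{CN} predict a logarithmically vanishing effective coupling and, in analogy with the Mermin--Wagner theorem, the absence of a localized phase. We prove the first prediction at small coupling and the second at every coupling.

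Two difficulties do not occur with neutral mesons:
\begin{itemize}
\item[--] there is no candidate for the representation, since the effective coupling decays too slowly for Fock space and yet leaves no classical field to subtract;
\item[--] there are no asymptotic vacua, so wave operators cannot be built on a known space of final states.
\end{itemize}
Accordingly, the approach has three ingredients:
\begin{itemize}
\item[--] Pizzo's iteration, applied to observables and with no dressing transformation;
\item[--] Huygens' principle, whose use for massless fields goes back to Buchholz \cite{Bu}, and which here controls the commutant of the outgoing field;
\item[--] Ginibre's duplication of the system \cite{Gi,BLU}, which gives uniqueness of the ground state at any coupling.
\end{itemize}

The results have limits. Recoil is treated only in the spectral part, in the regime of \cite{Pi}: large mass and small coupling. The scattering theory has no restriction on coupling or energy, but it is for infinite mass. Scattering of the recoiling nucleon is left open.

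\section*{Definition of the model}

Let $F$ be the symmetric Fock space over $L^2(\R^3;\C^2)$, with vacuum $\vac$, energy $H_f=d\Gamma(|k|)$ and momentum $P_f=d\Gamma(k)$. Put $\varphi(u)=a(u)+a^*(u)$ and $W(u)=e^{i\varphi(u)}$. For a scalar function $v$, we write $\varphi_1(v),\varphi_2(v)$ for the two components of the field. The charge states of the nucleon form a space $\C^2$, with Pauli matrices $\tau_1,\tau_2,\tau_3$. At total momentum $P$ the hamiltonian on $\C^2\otimes F$ is
\[
H_P=\frac{(P-P_f)^2}{2m}+H_f+\tau_1\varphi_1(v)+\tau_2\varphi_2(v),\qquad v(k)=\frac{g\,\hat\varrho(k)}{\sqrt{2|k|}} .
\]
For $m=\infty$ the first term is omitted and the hamiltonian is called $H$.

Here $\hat\varrho(k)=\int\varrho(x)e^{-ik\cdot x}dx$, and $\varrho$ is real, radial, smooth and supported in the open unit ball, with $\hat\varrho(0)=1$. We assume the Wiener condition of \cite{KSK}, namely that $\hat\varrho$ has no real zeros. It is met by $\varrho_1*\varrho_1+\varrho_2*\varrho_2$ when $\varrho_2$ is a generic dilate of $\varrho_1$. Part I uses neither this condition nor the support of $\varrho$, and it also covers a sharp cut-off in $k$.

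\medskip\noindent\emph{Standard facts.}

i) $H_P$ is self-adjoint on the domain of the uncoupled operator and bounded below. We have $\|a(u)\chi\|\le\||k|^{-1/2}u\|\,\|H_f^{1/2}\chi\|$. With $\tn u=\|(1+|k|^{-1/2})u\|$, this gives
\begin{equation}\label{cont}
\|(W(u)-W(u'))\chi\|\le C(1+\|u\|)\,\tn{u-u'}\,\|(H_f+1)^{1/2}\chi\| .
\end{equation}

ii) The hamiltonian commutes with the charge and with two reflections,
\[
Q=\tfrac12\tau_3+d\Gamma\begin{pmatrix}0&-i\\ i&0\end{pmatrix},\qquad
S_1=\tau_1\otimes\Gamma\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
S_2=\tau_2\otimes\Gamma\begin{pmatrix}-1&0\\0&1\end{pmatrix}.
\]
The group $G$ generated by the $e^{i\theta Q}$ and $S_1$ acts on $(\tau_1,\tau_2)$ and on $(\varphi_1,\varphi_2)$ as $O(2)$. It is irreducible on $\C^2\otimes\vac$. Since $S_1S_2=-S_2S_1$, \emph{the two reflections have no common eigenvector.}

iii) Let $\fB$ be the union over $\sigma>0$ of the algebras of bounded operators acting on the nucleon and on the modes $|k|>\sigma$. A function $f$ which is square integrable on each set $\{|k|>\sigma\}$ defines the \emph{coherent representation}
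$\pi_f(B)=W(f1_{|k|>\sigma})BW(f1_{|k|>\sigma})^*$ of $\fB$.
It is irreducible, and $\pi_f\cong\pi_{f'}$ if and only if $f-f'\in L^2$. Likewise, a coherent representation of the Weyl operators is $u\mapsto e^{i\ell(u)}W(u)$ with $\ell$ real linear. Two of these are equivalent if and only if $\ell-\ell'$ is bounded in the $L^2$ norm.

\section*{Main results}

The first result concerns the moving nucleon. For $0<\lambda<1$ put $\sigma_n=\lambda^{n+1}$. Let $F_n$ be the Fock space of the modes $|k|>\sigma_n$, and $H_n$ the hamiltonian $H_P$ with only these modes retained.

\begin{thmA}
There are $\lambda,m_0,g_0,C>0$ such that the following holds for $m_0\le m\le\infty$, $0<g\le g_0$ and $|P|\le\sqrt m$.
\begin{itemize}
\item[(a)] The lowest eigenvalue of $H_n$ is doubly degenerate, with gap at least $\sigma_n/2$. Compressed to this doublet, $\tau_1$ and $\tau_2$ are $Z_n$ times Pauli matrices, where
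\[
C^{-1}\le Z_n^2\,(1+g^2|\log\sigma_n|)\le C .
\]
\item[(b)] There is a pure, $G$-invariant state $\omega_P$ on $\fB$ such that $\ip{\chi_n}{B\chi_n}\to\omega_P(B)$ for every sequence of unit vectors whose mean energy tends to $\inf\operatorname{spec}H_P$. This applies to any normalized ground states $\Psi_n$ of $H_n$.
\item[(c)] The representation defined by $\omega_P$ is inequivalent to every coherent representation. If functions $f_n\in L^2$ converge in $L^2(|k|>\sigma)$ for each $\sigma>0$, then $W(f_n)\Psi_n\to0$ weakly.
\end{itemize}
\end{thmA}

For neutral mesons, a suitable sequence $W(f_n)\Psi_n$ converges strongly to the one particle improper state \cite{Pi}. By (c), no such state exists for charged mesons. Its role is taken by $\omega_P$.

The second result concerns scattering. Write $\alpha_t(B)=e^{itH}Be^{-itH}$.

\begin{thmB}
Let $m=\infty$ and let $g\ne0$ be arbitrary. For $\tn u<\infty$ the strong limits
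\[
W^\pm(u)=\lim_{t\to\pm\infty}\alpha_t\big(W(e^{-it|k|}u)\big)
\]
exist, and:
\begin{itemize}
\item[(a)] the operators $W^+(u)$ act irreducibly on the whole space $\C^2\otimes F$, and so do the $W^-(u)$;
\item[(b)] neither representation is equivalent to a coherent one, and $H$ has no eigenvector;
\item[(c)] there is a $G$-invariant state $\omega_0$ such that $\alpha_t(B)\to\omega_0(B)\one$ weakly as $t\to\pm\infty$, for every $B=b\otimes W(u)$ with $b$ a matrix.
\end{itemize}
\end{thmB}

Part (a) is asymptotic completeness in a strong form: every observable is a function of the outgoing mesons alone. This includes $Q$, whose spectrum is half-integer although each meson has charge $\pm1$. By (c), the nucleon ends as a proton with probability $\frac12$, whatever the initial state.

\part{Spectral analysis}

The cut-off is removed one shell at a time, as in \cite{Pi}. The unperturbed level is now a doublet, which the symmetry protects from splitting. We follow the $2\times2$ matrix by which an observable acts on it. Each shell depolarizes this matrix slightly, and the sum of these effects diverges.

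In this part $C$ depends only on $\varrho$, and $C_\lambda$ also on $\lambda$. We first take $\lambda$ small, then $m\ge\lambda^{-2}$, then $g$ small.

\section{Construction of the ground doublets}

Let $E_n=\inf\operatorname{spec}H_n$, $K_n=H_n-E_n$ and $\hat K_n=\min(K_n,1)$. The induction hypothesis is:
\begin{quote}
$(\mathrm I_n)$\quad $\ker K_n$ is the range of an isometry $I_n:\C^2\to\C^2\otimes F_n$ which intertwines the actions of $G$, and $K_n\ge\sigma_n/2$ on its orthogonal complement.
\end{quote}
Put $\Pi_n=I_nI_n^*$ and $w_n=(1+\hat K_n/\sigma_n)^{-1}$. For a bounded operator $B$ on $\C^2\otimes F_n$ define
\[
B_n=I_n^*BI_n,\qquad |B|_n=\|w_n^{1/4}Bw_n^{1/4}\|\ \ge\ \|B_n\| .
\]
By covariance, $I_n^*\tau_aI_n=Z_n\tau_a$ for $a=1,2$, with $Z_n$ real. Put $Y_n=\max_{a=1,2}|\tau_a|_n\le1$. For small $\lambda$,
\begin{equation}\label{gam}
\gamma_n:=\int_{\sigma_{n+1}<|k|<\sigma_n}\frac{|v|^2}{|k|^2}\in[\pi,3\pi]\cdot g^2|\log\lambda|,\qquad
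\int_{|k|<\sigma_n}\frac{|v|^2}{|k|}\le Cg^2\sigma_n .
\end{equation}

Adjoin to $F_n$ some softer modes, with total energy $h$ and total momentum $q$, without coupling them. Then $K_n$ becomes
\[
K^+=K_n+h-\frac{q\cdot p}m+\frac{q^2}{2m},
\]
where $p$ is $P$ minus the momentum of the modes in $F_n$.

\begin{lemma}\label{comp}
On $\{h\le1\}$ we have $\pm(K^+-K_n-h)\le2m^{-1/2}(K_n+h)$. On $\{h>1\}$ we have $K^+\ge h/3$. In particular $K^+\ge(\hat K_n+h)/6$.
\end{lemma}

\begin{proof}
Completing the square gives $H_n\ge p^2/2m-Cg^2$. The vacuum, as trial vector, gives $E_n\le\frac12$. Hence $p^2/2m\le K_n+1$. For $|q|\le h\le1$ we obtain
\[
\pm q\cdot p/m\le h(2/m)^{1/2}(K_n+1)^{1/2}\le(2/m)^{1/2}(K_n+h),\qquad q^2/2m\le h/2m .
\]
For $h>1$, the lower bound on $H_n$ at momentum $P-q$ gives $K^+\ge h-Cg^2-\frac12\ge h/3$.
\end{proof}

\begin{lemma}\label{step}
Assume $(\mathrm I_n)$. Then $(\mathrm I_{n+1})$ holds, and every bounded $B$ on $\C^2\otimes F_n$ satisfies
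\begin{gather}
|B|_{n+1}\le C_1\|B_n\|+\tfrac14|B|_n,\label{s1}\\
\big\|B_{n+1}-B_n-\gamma_nZ_n^2(\tau_1B_n\tau_1+\tau_2B_n\tau_2-2B_n)\big\|\le Cg^2Y_n^2|B|_n .\label{s2}
\end{gather}
The constants $C$ and $C_1\ge1$ do not depend on $\lambda$.
\end{lemma}

\begin{proof}
Write $\sigma=\sigma_n$, $\sigma'=\sigma_{n+1}$ and $w=w_n$, and adjoin the shell $\sigma'<|k|\le\sigma$. Then $H_{n+1}-E_n=K^++V$, where $V$ is the coupling to the shell, with form factor $v_s$. Let $I$ be $I_n$ tensored with the vacuum of the shell, and put $A=K^++\sigma'$.

\emph{Size of the perturbation.} By Lemma \ref{comp},
\[
6A\ge\hat K_n+h+\sigma'\ge(\sigma'/w)^{1/2}(h+\sigma')^{1/2}.
\]
By \eqref{gam}, both $a(v_s)(h+\sigma')^{-1/2}$ and $(h+\sigma')^{-1/2}a(v_s)$ have norm at most $C_\lambda g\sqrt\sigma$. By interpolation, so does $(h+\sigma')^{-1/4}a(v_s)(h+\sigma')^{-1/4}$. Therefore
\begin{equation}\label{small}
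\|A^{-1/2}VA^{-1/2}\|\le\varepsilon:=C_\lambda gY_n,\qquad \|A^{-1/2}BA^{-1/2}\|\le C_\lambda|B|_n/\sigma .
\end{equation}

\emph{The new doublet.} The kernel of $K^+$ is the range of $I$. On its complement, with projection $\bar\Pi$, we have $K^+\ge0.9\,\sigma'$. Moreover $I^*VI=0$. By min-max, $K^++V$ has exactly two eigenvalues below $0.8\,\sigma'$, and the lowest one, $\delta$, lies in $[-\varepsilon\sigma',0]$. Put
\[
R=\big(\bar\Pi(K^++V-\delta)\bar\Pi\big)^{-1},\qquad R_0=\bar\Pi(K^+)^{-1}.
\]
The eigenvalue equation says that the matrix $\delta+I^*VRVI$ is singular. This matrix commutes with $G$, so it is zero. Thus $\delta$ is doubly degenerate, $|\delta|\le C\varepsilon^2\sigma'$, and $(\mathrm I_{n+1})$ holds with
\[
I_{n+1}=N^{-1/2}(1-RV)I ,
\]
where the normalization $N$ is again a scalar.

\emph{Proof of \eqref{s1}.} We have $K_{n+1}+\sigma'\ge A/2\ge(\hat K_n+\sigma')/12$. Hence
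\[
w_{n+1}\le\frac{\sigma'}{K_{n+1}+\sigma'}+\sigma'\le\frac{C\sigma'}{\hat K_n+\sigma'}\le C(\Pi_n+\lambda w\Pi_n^\perp).
\]
Since the square root is operator monotone, $w_{n+1}^{1/2}\le CT^2$ with $T=\Pi_n+\lambda^{1/4}w^{1/4}\Pi_n^\perp$. So $|B|_{n+1}\le C\|TBT\|\le C(\|B_n\|+3\lambda^{1/4}|B|_n)$.

\emph{Proof of \eqref{s2}.} The Neumann series gives $R=R_0-R_0VR_0+r$ with $\|A^{1/2}rA^{1/2}\|\le C\varepsilon^2$. Also $I^*BR_0VI=0$, because $B$ and $R_0$ conserve the number of mesons in the shell. By \eqref{small},
\[
NB_{n+1}=B_n+I^*VR_0BR_0VI+I^*BR_0VR_0VI+I^*VR_0VR_0BI+O(C_\lambda\varepsilon^3|B|_n).
\]
For small $g$ the remainder is at most $g^2Y_n^2|B|_n$. Let $R_k$ be the inverse of $K^+$ at $q=k$, $h=|k|$. The second and third terms equal
\[
\sum_a\int|v_s|^2\,I_n^*\tau_aR_kBR_k\tau_aI_n\,dk,\qquad
\sum_a\int|v_s|^2\,I_n^*B\,K_n^{-1}\Pi_n^\perp\,\tau_aR_k\tau_aI_n\,dk ,
\]
and the fourth is analogous to the third. Lemma \ref{comp}, the gap and $m^{-1/2}\le\lambda$ give
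\[
\big\|w^{-1/4}(R_k-\Pi_n/|k|)w^{-1/4}\big\|\le C/\sigma,\qquad
\big\|w^{-1/4}K_n^{-1}\Pi_n^\perp w^{-1/4}\big\|\le C/\sigma .
\]
The term in which both $R_k$ are replaced by $\Pi_n/|k|$ is $\gamma_nZ_n^2\sum_a\tau_aB_n\tau_a$. Every other term is at most $CY_n^2|B|_n\int|v_s|^2/(\sigma|k|)\le Cg^2Y_n^2|B|_n$. The choice $B=\one$ gives $N=1+2\gamma_nZ_n^2+O(g^2Y_n^2)$. Dividing by $N$ proves \eqref{s2}.
\end{proof}

\begin{corollary}\label{flow}
For all $n$, $(\mathrm I_n)$ holds, $Y_n\le4C_1Z_n$, and $\gamma_nZ_n^3\le Z_n-Z_{n+1}\le3\gamma_nZ_n^3$.
\end{corollary}

\begin{proof}
To start, take $\C^2$ as the old system and adjoin all modes $|k|>\sigma_0$. Then $K^+\ge(1-m^{-1/2})h$, and $V$ has form bound $C_\lambda g$ relative to $K^++\sigma_0$. The construction of the new doublet gives $(\mathrm I_0)$ and $Z_0\ge\frac12$.

Assume $Y_n\le4C_1Z_n$. For $B=\tau_a$, \eqref{s2} reads $Z_{n+1}=Z_n-2\gamma_nZ_n^3+O(g^2Z_n^3)$. If $|\log\lambda|$ is large, the error is smaller than $\gamma_nZ_n^3$. In particular $Z_{n+1}\ge Z_n/2$, and \eqref{s1} gives $Y_{n+1}\le2C_1Z_n\le4C_1Z_{n+1}$.
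\end{proof}

It follows that $Z_{n+1}^{-2}-Z_n^{-2}$ lies between two positive multiples of $g^2|\log\lambda|$. This proves Theorem A(a), and it shows that $\sum_n\gamma_nZ_n^2=\infty$.

\section{The limit state}

\begin{lemma}\label{lim}
For each $B\in\fB$ there is a number $\omega_P(B)$ such that $|B-\omega_P(B)|_n\to0$.
\end{lemma}

\begin{proof}
Let $B$ be self-adjoint and $n$ large. Put $\beta_n=\frac12\operatorname{tr}B_n$, $x_n=\|B_n-\beta_n\|$ and $y_n=|B-\beta_n|_n$. The map $b\mapsto\tau_1b\tau_1+\tau_2b\tau_2-2b$ multiplies $\one,\tau_1,\tau_2,\tau_3$ by $0,-2,-2,-4$. Lemma \ref{step}, applied to $B-\beta_n$, gives
\[
|\beta_{n+1}-\beta_n|\le Cg^2Z_n^2y_n,\qquad
x_{n+1}\le(1-2\gamma_nZ_n^2)x_n+Cg^2Z_n^2y_n,\qquad
y_{n+1}\le C_1x_n+\tfrac12y_n .
\]
For large $|\log\lambda|$, the numbers $s_n=\max(x_n,y_n/4C_1)$ therefore satisfy $s_{n+1}\le(1-\gamma_nZ_n^2)s_n$. So $s_n\to0$. Also $|\beta_{n+1}-\beta_n|\le\gamma_nZ_n^2s_n\le s_n-s_{n+1}$, so $\beta_n$ converges.
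\end{proof}

\begin{proof}[Proof of Theorem A(b), (c)]
Let $E(P)=\inf\operatorname{spec}H_P\le E_n$, and adjoin all modes $|k|\le\sigma_n$. Their coupling is at least $-h/6-Cg^2\sigma_n$. By Lemma \ref{comp},
\[
H_P-E(P)\ge H_P-E_n\ge\hat K_n/6-Cg^2\sigma_n .
\]
In particular $E_n\to E(P)$. A unit vector $\chi$ of mean energy at most $E(P)+\sigma_n$ has $\ip\chi{w_n^{-1}\chi}\le C$, so that
\[
|\ip\chi{B\chi}-\omega_P(B)|\le C\,|B-\omega_P(B)|_n .
\]
This proves the convergence in (b). It also shows that $\omega_P$ is a $G$-invariant state with $\omega_P(w_n^{-1})\le C$. If a state $\omega$ is dominated by a multiple of $\omega_P$, then $\omega(w_n^{-1})$ is bounded in $n$. The same inequality then gives $\omega=\omega_P$. Hence $\omega_P$ is pure.

Suppose $\omega_P$ were a vector state of some $\pi_f$. Invariance under $e^{i\pi Q}$ gives $\pi_f\cong\pi_{-f}$, that is, $f\in L^2$. Then $\omega_P$ is given by a vector of $\C^2\otimes F$. Being invariant, this vector is a common eigenvector of $S_1$ and $S_2$, which is impossible.

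Finally let $f_n\to f$ as in (c), and let $\phi$ be a weak limit point of $W(f_n)\Psi_n$. For $B\ge0$, the operators $W(f_n)B^{1/2}W(f_n)^*$ converge strongly to $\pi_f(B^{1/2})$. Hence $\ip\phi{\pi_f(B)\phi}\le\omega_P(B)$. If $\phi\ne0$, purity would make $\omega_P$ a vector state of $\pi_f$. So $\phi=0$.
\end{proof}

\part{Scattering theory}

From now on $m=\infty$ and $g\neq0$ is arbitrary. Nothing from Part I is used. We study the commutant $\cC$ of the outgoing field, which contains whatever is left of the nucleon after the scattering.

\medskip\noindent\emph{Content of the sections.} Section 3 constructs the asymptotic fields. In Section 4 we show that $\cC$ is finite dimensional, and deduce that the mean values of $\tau_1$ and $\tau_2$ vanish in stationary states. Section 5 shows that stationary states are ground states. Section 6 shows that the ground state is unique. Section 7 concludes that $\cC$ is trivial.

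\section{Asymptotic fields}

Only the radial modes are coupled, and the others form a free tensor factor. Until Section 7, $\cH$ and $H$ refer to the radial system. Its one-meson space is $L^2(\R_+,dk;\C^2)$. Put $E=\inf\operatorname{spec}H$, $K=H-E$, $\one_\Sigma=1(K\le\Sigma)$ and $\psi_t=e^{-itH}\psi$.

For $f\in C_c^\infty(\R;\R^2)$, with unitary Fourier transform $\hat f$, define
\[
\kappa f=\sqrt k\,\hat f(k),\qquad J(f)=\varphi(\kappa f),\qquad W(f)=e^{iJ(f)},\qquad f_t(y)=f(y+t).
\]
The functions $\kappa f$ are dense for the norm $\tn\cdot$. One has $[J(f),J(\eta)]=-i\int f\cdot\eta'$, and the free evolution maps $J(f)$ to $J(f_t)$. The hamiltonian is
\[
H=H_f+\tau_1J_1(\rho)+\tau_2J_2(\rho),\qquad \rho(y)=2\pi g\int\varrho(y,x_\perp)\,dx_\perp .
\]
Thus $\supp\rho\subset(-1,1)$, $\int\rho\ne0$, and $\hat\rho$ has no real zeros. The radial form factor $v=\kappa\rho$ is real and has constant sign. The incoming region is $y<-1$ and the outgoing region is $y>1$.

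Let $\cA(I)$ be the von Neumann algebra generated by the $W(f)$ with $\supp f\subset I$. We use Haag duality for this net \cite{BS}: on Fock space, $\cA(b,\infty)'=\cA(-\infty,b)$. A \emph{Weyl polynomial} is a finite sum $\sum b_j\otimes W(f_j)$ with matrices $b_j$. Put
\[
M=B(\C^2)\otimes\cA(-\infty,1),
\]
which is the commutant of $\cA(1,\infty)$ in $\cH$. Let $M_0\subset M$ consist of the Weyl polynomials with all $\supp f_j\subset(-\infty,1)$.

Write $\tau_a(t)=\alpha_t(\tau_a)$. The domain of $H$ is invariant under the evolution and is a core for every $J(f)$. Differentiating on it, we find
\begin{equation}\label{eom}
\alpha_t(J(f_{-t}))=J(f)+\sum_a\int_0^t\beta_a^f(s)\tau_a(s)\,ds,\qquad \beta^f_a(s)=\int\rho(y)f_a'(y-s)\,dy .
\end{equation}
Since $\beta^f$ has compact support, the left side is constant for large $\pm t$. Its values are the asymptotic fields $J^\pm(f)$, and $W^\pm(f)=e^{iJ^\pm(f)}$. They satisfy $\alpha_t(W^\pm(f))=W^\pm(f_t)$. Moreover
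\begin{equation}\label{huy}
W^+(f)=W(f)\ \text{ if }\supp f\subset(1,\infty),\qquad W^-(f)=W(f)\ \text{ if }\supp f\subset(-\infty,-1).
\end{equation}
This is Huygens' principle. It has two consequences.
\begin{itemize}
\item[--] Any time translate of a Weyl polynomial commutes with $W^-(f_t)$ and with $W^+(f_{-t})$ once $t$ is large.
\item[--] The algebras $\alpha_t(M)$ decrease as $t$ grows. Their intersection is the commutant $\cC$ of all the $W^+(f)$.
\end{itemize}

A \emph{stationary state} is a state $\omega$ on $B(\cH)$, not necessarily normal, which is invariant under $\alpha_t$ and has $\omega(\one_\Sigma)=1$ for some $\Sigma$.

\begin{lemma}\label{vac}
Every stationary state satisfies $\omega(W^\pm(f))=e^{-\|\kappa f\|^2/2}$.
\end{lemma}

\begin{proof}
We use the identity
\begin{equation}\label{dW}
\partial_\lambda W(\lambda u)=ia^*(u)W(\lambda u)+iW(\lambda u)a(u)-\lambda\|u\|^2W(\lambda u).
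\end{equation}
For a unit vector $\chi$ it gives $|\ip\chi{W(u)\chi}-e^{-\|u\|^2/2}|\le2\|a(u)\chi\|$. By Plancherel's theorem, $\int\|a(\kappa f_s)\chi\|^2ds\le C_f\ip\chi{H_f\chi}$. Given $T$, take $\pm t$ so large that $W^\pm(f_s)=\alpha_t(W(f_{s-t}))$ for $0\le s\le T$. Applying the two bounds to $\chi=\psi_t$, with $\psi\in\one_\Sigma\cH$, we obtain
\[
\Big\|\one_\Sigma\Big(\frac1T\int_0^T\alpha_s(W^\pm(f))\,ds-e^{-\|\kappa f\|^2/2}\Big)\one_\Sigma\Big\|\le CT^{-1/2}.
\]
The integrand is norm continuous between the two projections. Apply $\omega$ and let $T\to\infty$.
\end{proof}

\section{Finite multiplicity and screening}

For finitely many vectors $\zeta_l\in\cH$ write $\|Y\|_\zeta=(\sum_l\|Y\zeta_l\|^2)^{1/2}$.

\begin{lemma}\label{cpt}
For each $\delta>0$ there are finitely many vectors $\zeta_l$ with the following properties.
\begin{itemize}
\item[(a)] For every unit vector $\psi\in D(H)$ and all sufficiently large $t$,
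\[
\|Y\psi_t\|\le\delta\|Y\|+\|Y\|_\zeta\qquad\text{for all }Y\in M .
\]
\item[(b)] For every stationary state $\omega$ and every $Y\in M_0$, we have $\omega(Y^*Y)^{1/2}\le C_\Sigma\delta\|Y\|+\|Y\|_\zeta$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $V=e^{4iH_f}e^{-4iH}$. For $Y\in M$ we have $\alpha_4(Y)=V^*\tilde YV$, where $\tilde Y=e^{4iH_f}Ye^{-4iH_f}$ lies in $B(\C^2)\otimes\cA(-\infty,-3)$. Lemma A1 of Appendix A provides a Weyl polynomial $V'=\sum_{j=1}^rb_j\otimes W(f_j)$ such that
\[
\limsup_{t\to\infty}\|(V-V')\psi_t\|\le\delta/2,\qquad\|(V-V')\one_\Sigma\|\le C_\Sigma\delta .
\]
It does not depend on $\psi$ or $\Sigma$.

Choose a smooth $\theta$ equal to $1$ on $y\le-2.5$ and to $0$ on $y\ge-1.5$. Up to a phase, $W(f_j)=W((1-\theta)f_j)W(\theta f_j)$. The first factor is unitary and commutes with $\tilde Y$ and $b_j$. Hence, for every $\chi$,
\[
\|\tilde YV'\chi\|\le\sum_j\|T_j\chi\|,\qquad T_j=\tilde Y\,(b_j\otimes W(\theta f_j))\in B(\C^2)\otimes\cA(-\infty,-1).
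\]
If $T$ has matrix entries $T^{il}$, then $T^*T\le2\cdot\one\otimes\sum_{il}T^{il*}T^{il}$. The vacuum expectation of the last sum is $\sum_l\|T(e_l\otimes\vac)\|^2$, where $e_1,e_2$ is the basis of $\C^2$. So in any state which is the vacuum on the incoming algebra, $\sum_j\|T_j\chi\|$ is at most $\|Y\|_\zeta$, with
\[
\zeta_{jl}=\sqrt{2r}\;e^{-4iH_f}(b_j\otimes W(\theta f_j))(e_l\otimes\vac).
\]
A stationary state is the vacuum on incoming Weyl polynomials, by Lemma \ref{vac} and \eqref{huy}. Taking for $\chi$ its GNS vector proves (b).

For (a) take $\chi=\psi_t$. For $t\ge0$, $\alpha_t$ acts on $\cA(-\infty,-1)$ as the free evolution and maps it onto $\cA(-\infty,-1-t)$. These algebras have trivial intersection. By weak compactness of the unit ball, the norm distance between the state of $\psi$ and the vacuum on $\cA(-\infty,-1-t)$ tends to zero. This gives (a) at time $t+4$.
\end{proof}

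\begin{corollary}\label{fin}
The algebra $\cC$ is finite dimensional.
\end{corollary}

\begin{proof}
Fix $\delta=\frac14$. Let $p_1,\dots,p_r$ be non-zero orthogonal projections in $\cC$. Choose unit vectors $\psi^i\in D(H)$ with $\|p_i\psi^i\|\ge\frac34$. Since $\alpha_{-t}(p_i)\in\cC\subset M$, Lemma \ref{cpt}(a) gives $\|\alpha_{-t}(p_i)\|_\zeta\ge\frac12$ for all $i$, once $t$ is large. Summing the squares, $r\le4\sum_l\|\zeta_l\|^2$. A von Neumann algebra with such a bound is finite dimensional.
\end{proof}

The next lemma plays the part of the Mermin--Wagner theorem. Introduce the seminorm
\[
\sn B=\lim_{\varepsilon\to0}\|\one_\varepsilon B\one_\varepsilon\| .
\]

\begin{lemma}\label{scr}
For $a=1,2$ and every stationary state, $\omega(\tau_a)=0$. Consequently $\sn{\tau_a}=0$.
\end{lemma}

\begin{proof}
Let $\eta\in C_c^\infty(\R)$ be even, monotone on $\R_+$ and equal to $1$ on $[-1,1]$. Put $f^n(y)=n^{-1}\sum_{j=n+1}^{2n}\eta(2^{-j}y)$. The vectors $\kappa\eta(2^{-j}\cdot)$ have equal norms, and their scalar products tend to zero as the indices separate. Hence $\|\kappa f^n\|\to0$. By \eqref{eom},
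\[
A_n:=J_a^+(f^n)-J_a(f^n)=\int_0^\infty\beta_n(s)\tau_a(s)\,ds .
\]
Here $\int_0^\infty\beta_n=\int\rho$, $\int|\beta_n|\le2\|\rho\|_1$, and $\beta_n(s)=0$ for $0\le s\le2^n-1$.

Let $\bar A$ be a weak limit point of the $A_n$. It lies in every $\alpha_t(M)$, hence in $\cC$. Each $X\in\cC$ commutes with $J_a^+(f^n)$, while $J_a(f^n)\to0$ on vectors with finitely many mesons. So $\bar A$ is in the centre of $\cC$. By Corollary \ref{fin}, the continuous group $e^{i\theta Q}$ fixes this centre pointwise. But $e^{i\pi Q}$ changes the sign of $A_n$. Thus $A_n\to0$ weakly.

By Lemma \ref{cpt}(b), $\omega$ is strongly continuous on the unit ball of $M_0$. By Kaplansky's density theorem, $\omega|_{M_0}$ extends to a normal state $\tilde\omega$ of $M$. For $t>0$ we have $\tau_a(t)=V(t)^*\tau_aV(t)$ with $V(t)=e^{itH_f}e^{-itH}$. Lemma A1 approximates $V(t)$ by contractions in $M_0$, both strongly and in norm on $\one_\Sigma\cH$. Hence $\tilde\omega(\tau_a(t))=\omega(\tau_a(t))=\omega(\tau_a)$. It follows that $\omega(\tau_a)\int\rho=\tilde\omega(A_n)\to0$.

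Finally, if $\chi_n\in\one_{1/n}\cH$ are unit vectors, every weak$^*$ limit point of their states is stationary. So $\ip{\chi_n}{\tau_a\chi_n}\to0$, which means $\sn{\tau_a}=0$.
\end{proof}

\section{Stationary states are ground states}

Call $B\in B(\cH)$ \emph{tame} if $\|(\one-\one_{\Sigma'})B\one_\Sigma\|\to0$ as $\Sigma'\to\infty$ for each $\Sigma$, and likewise for $B^*$. Tame operators form a $C^*$-algebra invariant under $\alpha_t$. It contains every operator which, together with its adjoint, is bounded on $D(K^{1/2})$. We say that a bounded sequence $B_n$ converges to $B$ \emph{in energy} if $\|(B_n-B)\one_\Sigma\|\to0$ for each $\Sigma$.

Fix a stationary state $\omega$, and let $(\pi,\Omega)$ be its GNS representation of the tame algebra. Since $\pi(\one_\Sigma)\uparrow\one$, convergence in energy implies strong convergence under $\pi$. In particular the group $U_t\pi(B)\Omega=\pi(\alpha_t(B))\Omega$ is strongly continuous. Write $U_t=e^{itL}$.

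The operator $J(f)^2\one_\Sigma$ is bounded. Hence $(W^\pm(\lambda f)-W(\lambda f))/i\lambda$ converges in energy, as $\lambda\to0$, to the integral in \eqref{eom}. So \eqref{eom} also relates the generators of the Weyl groups in the representation $\pi$. We now drop $\pi$ from the notation. Let $\mathfrak A$ be the $*$-algebra generated by the time translates of Weyl polynomials, and $\cK$ the closure of $\mathfrak A\Omega$.

\begin{theorem}\label{pos}
$L\ge0$ on $\cK$.
\end{theorem}

\begin{proof}
\emph{Step 1: every $\Phi\in\cK\cap\ker L$ is a vacuum for $W^+$ and for $W^-$.} Put $c=e^{-\|\kappa f\|^2/2}$. By Lemma \ref{vac}, $\Omega$ generates a Fock representation of $W^-$, so $W^-(f_t)\Omega\to c\,\Omega$ weakly. Each $A\in\mathfrak A$ commutes with $W^-(f_t)$ for large $t$. Hence $\ip\xi{W^-(f_t)\xi}\to c\|\xi\|^2$ for $\xi=A\Omega$, and by density for all $\xi\in\cK$. For $\xi=\Phi$ the left side does not depend on $t$. The same argument applies to $W^+(f_{-t})$. On the two Fock spaces generated by $\Phi$, the operator $L$ is the free hamiltonian, so it is non-negative there.

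\emph{Step 2.} This is the crossing argument of forward dispersion relations. Let $\Xi$ have $L$-spectrum in $(-\infty,-\delta]$ with $\delta>0$. Let $A$ be a product of operators $W^-(f)$, and $B$ a product of operators $W^+(f)$. By Step 1,
\[
F_1(t)=\ip\Xi{B\,U_tA\Phi},\qquad F_2(t)=\ip{U_{-t}\Xi}{A\,U_{-t}B\Phi}
\]
extend to bounded analytic functions on the upper and the lower half-plane respectively, and $|F_2(t)|\le Ce^{-\delta|\operatorname{Im}t|}$. For real $t>t_0$, $\alpha_t(A)$ commutes with $B$, so $F_1(t)=F_2(t)$. The two functions therefore join into a bounded analytic function on $\operatorname{Re}t>t_0$. It decays exponentially along half of the boundary line, so its logarithmic integral diverges and it vanishes identically. Hence $\ip\Xi{BA\Phi}=0$.

\emph{Step 3: $O_1\cdots O_n\Phi$ has non-negative $L$-spectrum whenever each $O_j$ is some $W^\pm(f)$.} Assume this for shorter products, and consider
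\[
(u_1,\dots,u_{n-1})\longmapsto\ip\Xi{O_1U_{u_1}O_2\cdots U_{u_{n-1}}O_n\Phi}.
\]
In each variable this is the boundary value of a bounded analytic function on the upper half-plane. On an open set of the variables, all incoming operators are translated far to the future of all outgoing ones. There they commute, and the function vanishes by Step 2. Continuing in one variable at a time, it vanishes everywhere.

\emph{Step 4.} Let $\cP\subset\cK$ be the closed span of the vectors of Step 3, with $\Phi$ ranging over $\cK\cap\ker L$. Let $e$ be the projection onto $\cP$. It commutes with $U_t$ and with the $W^\pm(f)$. So it commutes with
\[
J^+(f)-J^-(f)=\sum_a\int_\R\beta_a^f(s)\tau_a(s)\,ds .
\]
Thus the bounded function $D(s)=[e,\tau_a(s)]$ is annihilated by all $\beta_a^f$. Since $\hat\rho$ has no zeros, $D$ is constant, and so it commutes with $U_t$. Taking $s$ large and positive shows that $D$ commutes with $W^+(f)$. Taking $s$ large and negative shows that it commutes with $W^-(f)$. As $D$ also preserves $\cK$, it preserves $\cP$. Hence $(\one-e)\tau_ae=-(\one-e)De=0$.

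So $\cP$ is invariant under all $\tau_a(t)$, and under all matrices. By \eqref{eom} and Trotter's formula it is invariant under the $W(f)$. Since it contains $\Omega$, we have $\cP=\cK$.
\end{proof}

\begin{corollary}\label{low}
There are normal states $\phi_\eta$ on $B(\cH)$ such that, as $\eta\to0$, $\phi_\eta(K)\to0$ and $\phi_\eta(B)\to\omega(B)$ for every Weyl polynomial $B$.
\end{corollary}

The proof is in Appendix B.

\section{Uniqueness of the ground state}

\begin{theorem}\label{uni}
For each $B=b\otimes W(u)$ with $\tn u<\infty$, there is a number $\omega_0(B)$ such that $\sn{B-\omega_0(B)}=0$.
\end{theorem}

The proof uses Ginibre's duplication, in the spin basis of \cite{BLU}. Its first step is a switching argument of the kind used in \cite{GHS}. The use of a rotation to obtain uniqueness is modelled on the plane rotator \cite{BFL}.

A \emph{low sequence} is a sequence of unit vectors $\chi_n\in\one_{\varepsilon_n}\cH$ with $\varepsilon_n\to0$. Let $\osc(B)$ be the supremum, over pairs of low sequences, of $\limsup|\ip{\chi_n}{B\chi_n}-\ip{\chi_n'}{B\chi_n'}|$. We must show that $\osc(b\otimes W(u))=0$. A \emph{word} is an operator
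\[
w=s_0e^{-t_1K}s_1\cdots e^{-t_rK}s_r,\qquad s_j\in\{\one,\tau_1,\tau_2\},\quad t_j\ge0 .
\]
Words are contractions, and they are bounded on $D(K^{1/2})$.

\medskip\noindent\emph{The doubled system.} On $\cH\otimes\cH$ put $\mathbf K=K\otimes\one+\one\otimes K$, and mark the operators of the second copy by a prime. Choose a basis $|\pm\rangle$ of $\C^2$ in which $\tau_1$ is diagonal and $\tau_2$ exchanges the basis vectors. In $\C^2\otimes\C^2$ use the basis
\[
d_{1,2}=2^{-1/2}(|{++}\rangle\pm|{--}\rangle),\qquad d_{3,4}=2^{-1/2}(|{+-}\rangle\pm|{-+}\rangle).
\]
The matrices
\[
X_1=\tfrac12(\tau_1+\tau_1'),\quad X_2=\tfrac12(\tau_1-\tau_1'),\quad X_3=\tfrac12(\tau_2+\tau_2'),\quad X_4=\tfrac12(\tau_2'-\tau_2)
\]
exchange $d_1\leftrightarrow d_2$, $d_3\leftrightarrow d_4$, $d_1\leftrightarrow d_3$ and $d_2\leftrightarrow d_4$ respectively. Each annihilates the other two basis vectors. So all their entries are non-negative. The products $\tau_a\tau_a'$ are diagonal, with entries $\pm1$.

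Form the same four combinations of the fields, normalized to be canonical. The interaction becomes $\sqrt2\sum_jX_j\varphi^{(j)}(v)$. After a change of sign of the fields we may assume $v\le0$. Represent vectors by their components in the basis $d_i$ and in the Fock representation of the four new fields. In this representation $e^{-t\mathbf K}$ preserves positivity, since each term of its Dyson series does.

Write $|\xi|$ for the componentwise modulus, and $A\prec A'$ if $|A\xi|\le A'|\xi|$ for all $\xi$. This relation is preserved under products. We have
\begin{equation}\label{dom}
\tau_1\otimes\one\prec\tau_1\otimes\one,\qquad\tau_2\otimes\one\prec\one\otimes\tau_2,\qquad\tau_a\otimes\tau_a\prec\one .
\end{equation}
For two low sequences put $\xi_n=\chi_n\otimes\chi_n'$. Then $\ip{|\xi_n|}{e^{-\mathbf K}|\xi_n|}\ge\ip{\xi_n}{e^{-\mathbf K}\xi_n}\to1$. So the vectors $|\xi_n|$ also concentrate at zero energy in both copies, and
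\begin{equation}\label{prod}
\limsup|\ip{|\xi_n|}{(A\otimes A')|\xi_n|}|\le\sn A\,\sn{A'}\qquad\text{for bounded }A,A' .
\end{equation}

\begin{proof}[Proof of Theorem \ref{uni}]
\emph{Step 1: $\sn w=0$ if $\tau_1$ or $\tau_2$ occurs in $w$ an odd number of times.} For each $a$ which occurs an odd number of times, replace one letter $\tau_a$ by $\one$. Call the resulting word $\tilde w$. By \eqref{dom}, $w\otimes\tilde w\prec A\otimes A'$, where $A$ and $A'$ are words with at most one non-trivial letter. At least one of them has such a letter, and so has seminorm zero by Lemma \ref{scr}. By \eqref{prod}, every low sequence satisfies
\[
\ip{\chi_n}{w\chi_n}\,\ip{\chi_n}{\tilde w\chi_n}\to0 .
\]
As functions of $(t_1,\dots,t_r)$, both factors are analytic and bounded for $\operatorname{Re}t_j>0$. They are equicontinuous on $[0,\infty)^r$, because words are bounded on $D(K^{1/2})$. Along a subsequence both converge. The second limit equals $\pm1$ at $t=0$, since each letter occurs in $\tilde w$ an even number of times. By analyticity the first limit vanishes identically. Hence $\sn w=0$.

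\emph{Step 2: $\sn{UwU^*-w}=0$ for all words $w$ and all $U\in G$.} The span of the words and the seminorm are $G$-invariant. So the elements $U$ with this property form a normal subgroup of $G$. By Step 1 it contains $S_1$. It then contains $e^{i\theta Q}S_1e^{-i\theta Q}=e^{2i\theta Q}S_1$ for all $\theta$, and is all of $G$.

\emph{Step 3: $\osc(w)=0$ for all words.} Let $U\in G$ be the rotation $\tau_1\mapsto\tau_2$, $\tau_2\mapsto-\tau_1$. Apply $U^{-1}$ to the first copy and $U$ to the second. This automorphism $\Theta$ fixes $\mathbf K$ and acts by
\[
X_1\mapsto X_4,\qquad X_2\mapsto-X_3,\qquad X_3\mapsto X_2,\qquad X_4\mapsto-X_1 .
\]
Let $\mathbf w$ be a product of operators $X_j$ and $e^{-t\mathbf K}$ in which the total number of letters $X_2$ and $X_4$ is odd. Then both $\mathbf w$ and $-\Theta(\mathbf w)$ preserve positivity, so
\[
|\ip{\xi_n}{\mathbf w\xi_n}|\le\ip{|\xi_n|}{\mathbf w|\xi_n|}\le\ip{|\xi_n|}{(\mathbf w-\Theta(\mathbf w))|\xi_n|}.
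\]
The right side tends to zero by Step 2 and \eqref{prod}, since $\mathbf w$ is a linear combination of tensor products of words.

Now let $w$ be a word with $\sum t_j=T$. Exchanging the two copies changes the signs of $X_2$ and $X_4$ and fixes $X_1$ and $X_3$. So $w\otimes e^{-TK}-e^{-TK}\otimes w$ is a linear combination of such products $\mathbf w$. This proves that $\osc(w)=0$.

\emph{Step 4: the field.} For $0\le\lambda\le1$ let $\Delta(\lambda)$ be the supremum of $\osc(wW(\lambda'u)\tilde w)$ over all words $w,\tilde w$ and all $0\le\lambda'\le\lambda$. For a word $w$ with $\sum t_j=T$, the pull-through formula reads
\[
a(u)\,w=w\,a(e^{-Tk}u)-\sum_a\int_0^T\ip{e^{-tk}u_a}v\;w_{a,t}\,dt .
\]
Here $w_{a,t}$ is the word $w$ with $\tau_a$ inserted at time $t$. The total weight of the integrals is at most $2\tn u\tn v$, whatever the word. On $\one_1\cH$ the first term has norm at most $C\|k^{-1/2}e^{-Tk}u\|$.

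Differentiate $wW(\lambda u)\tilde w$ by \eqref{dW}. Move $a(u)$ to the right end and $a^*(u)$ to the left end by the pull-through formula. Multiplying by $e^{-T'K}$ at both ends does not change the oscillation, and it makes the two boundary terms vanish as $T'\to\infty$. At $\lambda=0$ the oscillation is zero by Step 3. Fatou's lemma now gives $\Delta(\lambda)\le C\int_0^\lambda\Delta$, so $\Delta\equiv0$. Every matrix $b$ is a linear combination of words, and the theorem follows.
\end{proof}

By its definition, $\omega_0$ is $G$-invariant. By Corollary \ref{low}, \emph{every stationary state coincides with $\omega_0$ on Weyl polynomials.}

\section{Completeness and the asymptotic representation}

\begin{proof}[Proof of Theorem B]
By \eqref{cont} and density, $W^\pm(u)$ exists whenever $\tn u<\infty$, and it lies in the von Neumann algebra generated by the $W^\pm(f)$. On the non-radial factor, $W^\pm(u)=W(u)$. It suffices to treat $t\to+\infty$, since complex conjugation in the basis $|\pm\rangle$ commutes with $H$ and reverses time.

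(a) Let $\psi\in\one_\Sigma\cH$ be a unit vector. Let $\omega_\psi$ be a weak$^*$ limit point of the states $T^{-1}\int_0^T\ip{\psi_t}{\cdot\,\psi_t}dt$ as $T\to\infty$. It is stationary. By Lemma \ref{cpt}(a), its restriction to $M$ is normal. It equals $\omega_0$ on $M_0$, so this restriction does not depend on $\psi$.

If $X\in\cC$ commutes with $H$, then $\ip\psi{X\psi}=\omega_\psi(X)$ does not depend on $\psi$. Hence $X$ is a scalar. On the finite dimensional algebra $\cC$, the group $\alpha_t$ is inner, with a self-adjoint generator in $\cC$. This generator is fixed by $\alpha_t$, so it is a scalar. Therefore all of $\cC$ commutes with $H$, and $\cC=\C\one$. The Fock representation of the non-radial modes is also irreducible, so (a) follows.

(b) Suppose $W^+(u)$ were unitarily equivalent to $e^{i\ell(u)}W(u)$. Conjugation by $e^{i\pi Q}$ maps $W^+(u)$ to $W^+(-u)$. So $\ell$ and $-\ell$ define equivalent representations, and $\ell$ is bounded. Then $W^+$ is the Fock representation and has a vacuum vector, unique up to a phase. The reflections $S_1$ and $S_2$ map vacua to vacua, so they would have a common eigenvector. This is impossible.

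An eigenvector of $H$ would define a stationary state. By Lemma \ref{vac} it would be a vacuum for $W^+$, which we have just excluded.

(c) Let $B$ be a Weyl polynomial. For large $t$, $\alpha_t(B)\in M$. Every weak limit point of $\alpha_t(B)$ lies in $\bigcap_t\alpha_t(M)=\C\one$. Applying the normal invariant state $\omega_\psi|_M$ shows that it equals $\omega_0(B)\one$. The estimate \eqref{cont} extends this to all radial $u$. On the non-radial factor, $W(e^{it|k|}u)$ converges weakly to its vacuum expectation.
\end{proof}

\section*{Appendix A}

Put $V(s)=e^{isH_f}e^{-isH}$.

\begin{lemA}
Let $s,\delta>0$. There is a Weyl polynomial $V'\in M_0$ with $\|V'\|\le1$ such that, for all $\psi\in D(H)$,
\[
\|(V(s)-V')\psi\|\le\delta\|(K+1)^{1/2}\psi\|,\qquad\limsup_{t\to\infty}\|(V(s)-V')\psi_t\|\le\delta\|\psi\| .
\]
\end{lemA}

\begin{proof}
Let $\mu(\chi)$ be $\|\chi\|$ plus the supremum of $\|J_a(\eta)\chi_t\|$ over $a=1,2$, over $0\le t\le s$, and over $\eta=\rho$ or $\eta=\rho'(\cdot-r)$ with $0\le r\le1$. Clearly $\mu(\psi)\le C\|(K+1)^{1/2}\psi\|$.

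By \eqref{eom}, $\alpha_t(J_a(\eta))$ differs from $J_a(\eta_t)$ by an operator of norm at most $\|\rho\|_1\|\eta'\|_1$. For $\psi\in D(H)$, the Riemann--Lebesgue lemma gives $a(\kappa\eta_t)\psi\to0$. Hence $\limsup_t\mu(\psi_t)\le C\|\psi\|$, with $C$ independent of $\psi$. It is therefore enough to prove $\|(V(s)-V')\chi\|\le\delta\mu(\chi)$ for arbitrary $\delta$.

We have $i\partial_tV(t)=Y(t)V(t)$ with $Y(t)=\sum_a\tau_aJ_a(\rho_t)$. Take a step $d=s/N\le1$ and put $t_j=jd$. For $t_j\le t\le t_{j+1}$,
\[
\|(Y(t)-Y(t_j))V(t)\chi\|\le2d\,\mu(\chi).
\]
By Duhamel's formula, $\|V(t_{j+1})\chi-e^{-idY(t_j)}V(t_j)\chi\|\le2d^2\mu(\chi)$.

The operators $J_1(\rho_{t_j})$ and $J_2(\rho_{t_j})$ commute, and $e^{-idY(t_j)}$ is the function $T(x)=e^{-id(x_1\tau_1+x_2\tau_2)}$ of this pair. Cut $T$ off outside a large disc, periodize it, and take a Fej\'er mean. This gives a matrix-valued trigonometric polynomial $\tilde T$ with
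\[
\|\tilde T(x)\|\le1,\qquad\|\tilde T(x)-T(x)\|\le\varepsilon(1+|x|).
\]
Substituting the two fields for $x$ yields a contraction $\tilde T_j\in M_0$. Put $V'=\tilde T_{N-1}\cdots\tilde T_0$. A telescopic sum gives
\[
\|(V(s)-V')\chi\|\le\sum_j\|V(t_{j+1})\chi-\tilde T_jV(t_j)\chi\|\le C(sd+N\varepsilon)\mu(\chi).
\]
Choose $N$ large, and then $\varepsilon$ small.
\end{proof}

\section*{Appendix B}

\begin{proof}[Proof of Corollary \ref{low}]
This is a passivity argument in the sense of \cite{PW}. Resetting the nucleon and finitely many modes to their ground state cannot lower the energy of $\omega$.

Given a small $\eta>0$, choose $\sigma\le\eta$ such that $k^{-1/2}v$ has norm at most $\eta$ outside $[\sigma,1/\sigma]$. Divide $[\sigma,1/\sigma]$ into finitely many intervals $\Delta_i$ with $\sup\Delta_i\le(1+\eta)\inf\Delta_i$. Let $k_\eta$ equal $\inf\Delta_i$ on $\Delta_i$, and $k$ elsewhere. Let $\fe$ be the span of the functions $v1_{\Delta_i}$ in both components, and $p$ the projection onto $\fe$. Then $p$ commutes with $k_\eta$, and $p\to\one$ strongly as $\eta\to0$. Since $k_\eta/k\to1$ uniformly, $\tn{u-pu}\to0$ whenever $\tn u<\infty$. Write
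\[
H=H'+R,\qquad H'=H_\fe+d\Gamma(k_\eta p^\perp),\qquad H_\fe=d\Gamma(k_\eta p)+\sum_a\tau_a\varphi_a(v1_{[\sigma,1/\sigma]}).
\]
The operator $H_\fe$ acts on $\C^2\otimes F(\fe)$ and has compact resolvent. Let $e_0,e_1,\dots$ be its eigenvectors in order of increasing energy, and $E_\fe$ its lowest eigenvalue. The operator $N=H'-E_\fe+1$ is comparable to $H_f+1$ as a form, uniformly in $\eta$. Moreover
\begin{equation}\label{R}
|\ip\xi{R\xi'}|\le C\eta\,\|N^{1/2}\xi\|\,\|N^{1/2}\xi'\|,\qquad|E_\fe-E|\le C\eta .
\end{equation}

Put $A_j=|e_0\rangle\langle e_j|\otimes\one$. This operator and its adjoint are bounded on $D(H)=D(H')$, so it is tame. It is a norm limit of integrals $\int_\fe c(u)\otimes W(u)\,du$, with $c$ continuous, compactly supported and matrix-valued. By \eqref{cont}, these integrals are limits in energy of Weyl polynomials. Hence $A_j\Omega\in\cK$.

Since $HA_j\one_\Sigma$ is bounded, the function $\omega(A_j^*\alpha_t(A_j))$ can be differentiated at $t=0$. Theorem \ref{pos} then gives $\omega(\one_\Sigma A_j^*[H,A_j]\one_\Sigma)\ge0$. With $\Pi^r=\sum_{j\le r}A_j^*A_j$, we have
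\[
\sum_{j\le r}A_j^*[H,A_j]=(E_\fe-H_\fe)\Pi^r+\sum_{j\le r}A_j^*RA_j-\Pi^rR .
\]
Here $\sum_jA_j^*NA_j\le N$, and $\Pi^r$ commutes with $N$. So \eqref{R} yields
\[
\omega\big((H_\fe-E_\fe)\Pi^r\big)\le C_\Sigma\,\eta\qquad\text{for all }r .
\]
The energy bound gives $\omega(\Pi^r)\to1$. Thus $\omega$ is given on $B(\C^2\otimes F(\fe))$ by a density matrix, whose mean value of $H_\fe$ is at most $E_\fe+C_\Sigma\eta$.

Let $\phi_\eta$ be this density matrix tensored with the vacuum of $\fe^\perp$. By \eqref{R}, $\phi_\eta(K)\le C_\Sigma\eta$. The states $\phi_\eta$ and $\omega$ agree on $b\otimes W(pu)$. Both have bounded energy, so \eqref{cont} gives $\phi_\eta(b\otimes W(u))\to\omega(b\otimes W(u))$.
\end{proof}

\end{document}
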